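# The minimax rate for estimating the spectrum of a covariance or variance-component matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the minimax risk for estimating the eigenvalues of a variance component in the Gaussian multivariate mixed model. The result holds for every design, dimension and sample size, with no parametric or commutativity assumption. For $n$ independent observations in $\mathbb R^p$, the rate is $\min\{1,\log(1+\sqrt{p/n})/\log(ep)\}$. In an undersampled regime we also find the exact constant, $\pi/8$. For proportional designs, we show that the null-space fraction of a genetic covariance matrix is consistently estimable if and only if the spectral gap at zero is much larger than $(\log p)^{-2}$.

## 1. Results

Consider the mixed model
$$Y=X\beta+\sum_{r=1}^k U_r\alpha_r\in\mathbb R^{n\times p}.$$
The matrices $X,U_1,\dots,U_k$ are known and arbitrary, and $\beta$ is unknown. The $\alpha_r$ are independent, with i.i.d. $N(0,\Sigma_r)$ rows. We assume only $0\preceq\Sigma_r\preceq I_p$. Other upper bounds can be absorbed into $U_r$.

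The target is the spectrum $\lambda_1\ge\dots\ge\lambda_p$ of $G=\sum_r g_r\Sigma_r$, for a known $g\in\mathbb R^k$. In quantitative genetics, $G$ is the genetic covariance matrix. Estimating its eigenvalue distribution and null space is the problem motivating the central limit theorem of Xie and Johnstone [15]. For $1\le q<\infty$, define
$$\mathfrak R_q=\inf_{\hat\lambda}\ \sup_{\beta,\Sigma_1,\dots,\Sigma_k}\mathbb E\Big(\frac1p\sum_{j=1}^p|\hat\lambda_j-\lambda_j|^q\Big)^{1/q}.$$
For sorted $\hat\lambda$, the loss is the Wasserstein-$q$ distance between the two spectral distributions.

Let $\Pi$ be the orthogonal projector onto $\operatorname{col}(X)^\perp$. Put $V=\sum_r\Pi U_rU_r^T\Pi$, with pseudoinverse $V^+$, and
$$J_{rs}=\|U_r^TV^+U_s\|_F^2 .$$
The $k\times k$ matrix $J$ is twice the single-trait REML Fisher information at unit variances. Let $u_1,\dots,u_k$ be an orthonormal eigenbasis of $J$, with eigenvalues $N_1,\dots,N_k$. Define
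$$\rho_p(N)=\min\Big\{1,\ \frac{\log(1+\sqrt{p/N})}{\log(ep)}\Big\},\qquad \rho_p(0)=1 .$$

**Theorem 1 (every design).** There is a constant $C=C(k,q)$ such that, for all $n$, $p$, $g$ and all designs,
$$C^{-1}\varepsilon\le\mathfrak R_q\le C\varepsilon,\qquad\text{where}\quad \varepsilon=\sum_{a=1}^k|\langle g,u_a\rangle|\,\rho_p(N_a).$$

Two special cases illustrate the formula.

* **Independent observations.** For $n$ samples from $N(0,\Sigma)$, the risk is of order $\rho_p(n)$. It is $1/\log p$ when $n\asymp p$. For all $n\ge p$ it is $\sqrt{p/n}/\log(ep)$, so the sample eigenvalues, with error $\sqrt{p/n}$, lose a logarithmic factor however large $n$ is.
* **The full-sibling design of [15].** With $F$ families of arbitrary sizes and $n\ge1.1F$ individuals, the risk for the family component is of order $\rho_p(F)$. Here $J\succeq cFI$ and $J_{11}\le F$, and the lower bound is (11) below.

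**Theorem 2 (exact constant).** Consider $n$ independent samples from $N(0,\Sigma)$, with $0\preceq\Sigma\preceq I_p$. If $p/n\to\infty$ and $\log(p/n)=o(\log p)$, then
$$\mathfrak R_1=\Big(\frac\pi8+o(1)\Big)\frac{\log(p/n)}{\log p}.$$

Thus, for $1/\log p\ll\epsilon\ll1$, the sample size needed for accuracy $\epsilon$ is $p^{1-(8/\pi+o(1))\epsilon}$.

The last result uses the normalized design matrices $K_r$ of (1) below. Its hypotheses hold in the full-sibling example when $F\asymp p$ and family sizes are bounded.

**Theorem 3 (null space).** Suppose $B^{-1}pI\preceq J\preceq BpI$ and $K_1\preceq(1-B^{-1})I$. Restrict $\Sigma_1$ to have spectrum in $\{0\}\cup[\delta,1]$. There are $c,C>0$, depending only on $k$ and $B$, such that for $p\ge C$ and $0<\delta\le c$,
$$c\,p^{-C\sqrt\delta}\le\inf_{\hat z}\sup\ \mathbb E\Big|\hat z-\frac{\dim\ker\Sigma_1}{p}\Big|\le C\,p^{-c\sqrt\delta}.$$
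In particular, uniformly consistent estimation is possible if and only if $\delta\log^2p\to\infty$.

### Previous work

For mixed models, Fan and Johnstone [7] found the bulk spectrum of MANOVA estimators, and [15] proved a CLT for linear spectral statistics in nested designs. Johnstone, Wu and Xie [8] obtained consistent, asymptotically normal estimators of the population spectra. They assume finite-dimensional parametric models, with the $\Sigma_r$ either simultaneously diagonalizable or having known eigenvectors. The nonparametric shrinkage method of [16] targets the best rotation-invariant matrix estimate, which is a different object from the population spectrum. I know of no earlier nonparametric minimax rate for the spectrum of a variance component.

For independent observations with $n\asymp p$, El Karoui [6] and Ledoit and Wolf [11] proved consistency. Smooth and analytic trace functionals are treated in [9, 4]. The best bound I know for the whole spectrum in this regime is that of Kong and Valiant [10, Theorem 2]. It requires only four moments, and gives $O(\log\log p/\log p)$ for $q=1$ and $n\asymp p$. Their lower bounds concern relative estimation of a single moment, and recovery from finitely many moments. They do not give a matching minimax lower bound. To my knowledge, both halves of Theorem 1 are new even for $k=1$.

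The analogous problem for quantum states was recently settled; see [1] and its references. It concerns a different statistical experiment, and no result about it is used here.

### Methods and scope

The proof has three main ingredients.

1. Every design contains independent observations that carry a fixed fraction of its information, up to an additive constant.
2. Random complex weights remove the Marchenko–Pastur bias from analytic spectral statistics.
3. Changing the population eigenvalues one at a time reduces the lower bound to a rank-one spiked model.

Polynomial approximation and moment-matching priors are classical in functional estimation [12, 14]. Our weights give an analytic representation of the cycle statistics of [13, 10]. The rank-one second-moment calculation is standard, as in [3]. The elimination in Lemma 4 resembles empirical interpolation [2]. Integrality of eigenvalue counts is also used in [1] to pass from $L^2$ to $L^1$ bounds.

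The constants in Theorem 1 are not optimized, and the exact constant for fixed $p/n$ is not determined here.

**Notation.** We write $\|\cdot\|$ for the operator norm, $|\cdot|_r$ for vector norms, and $\mathrm i=\sqrt{-1}$. Constants $c,C$ depend only on $k,q$, and on $B$ in Section 7. For a complex symmetric matrix $Z$, the entrywise parts $\operatorname{Re}Z$ and $\operatorname{Im}Z$ are real symmetric, and $\|e^{\mathrm iZ}\|\le e^{\|\operatorname{Im}Z\|}$.

## 2. Reduction to independent observations

### 2.1 Removing the fixed effects

Let the columns of $Q$ form a basis of the range of $V$, with $Q^TVQ=I$. Then $Q^TX=0$ and $QQ^T=V^+$. The matrix $Q^TY$ is centered Gaussian with covariance $\sum_rK_r\otimes\Sigma_r$, where
$$K_r=Q^TU_rU_r^TQ\succeq0,\qquad\sum_rK_r=I,\qquad J_{rs}=\operatorname{tr}K_rK_s.\tag{1}$$

Our lower bounds compare two mixtures in total variation, and they transfer from $Q^TY$ to $Y$. To see this, note that $\Pi Y=VQ\,Q^TY$ is a function of the reduced data. Give $\beta$ independent $N(0,\sigma^2)$ entries. As $\sigma\to\infty$, the total variation distance between the laws of $(\Pi Y,(I-\Pi)Y)$ and $(\Pi Y,X\beta)$ tends to zero. The second component of the latter pair is independent noise.

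From now on, $Y$ denotes the reduced data. For $K(v)=\sum_rv_rK_r$, we have $\|K(v)\|\le|v|_\infty$ and $\operatorname{tr}K(v)^2=v^TJv$.

### 2.2 Extracting independent rows

**Lemma 4.** There are finitely many unit vectors $x_j$, with $x_i^TK_rx_j=0$ for all $r$ and all $i\ne j$, such that the vectors $\ell_j=(x_j^TK_rx_j)_{r\le k}$ satisfy
$$J\preceq2k^24^k\,(I+J'),\qquad J'=\sum_j\ell_j\ell_j^T .$$

*Proof.* We choose vectors in rounds. A round starts with a subspace $E_1$ and the matrices $M_r=K_r$. For $j=1,\dots,k$, do the following.

If the quadratic form of $M_j$ vanishes on $E_j$, skip $j$ and put $E_{j+1}=E_j$. Otherwise:

* choose a unit vector $x_j\in E_j$ maximizing $|x^TM_jx|$;
* rescale $M_j$ so that $x_j^TM_jx_j=1$;
* for $r>j$, replace $M_r$ by $M_r-(x_j^TM_rx_j)M_j$;
* put $E_{j+1}=E_j\cap\{K_1x_j,\dots,K_kx_j\}^\perp$.

These operations preserve the span of the matrices, so at the end we can write $K(v)=\sum_ja_jM_j$. In the rest of this paragraph, indices run over unskipped steps. By construction,
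$$x_j^TK(v)x_j=a_j+\sum_{i<j}a_i\,x_j^TM_ix_j,\qquad|x_j^TM_ix_j|\le1 .$$
Induction gives $\sum_j|a_j|\le2^k\max_j|\langle\ell_j,v\rangle|$. Hence every unit vector $x\in E_{k+1}$ satisfies
$$|x^TK(v)x|\le2^k\max_j|\langle\ell_j,v\rangle|,\tag{2}$$
where an empty maximum is zero.

Start the first round with the whole space, and each later round with the last subspace of the preceding round. Each chosen vector lowers the dimension, so only finitely many are chosen. They satisfy the stated orthogonality.

After $t$ rounds, the subspace has codimension at most $tk^2$. The compression of $K(v)$ to it differs from $K(v)$ by a matrix of rank at most $2tk^2$. Let $s_1\ge s_2\ge\cdots$ be the singular values of $K(v)$, padded with zeros. Then $s_{2tk^2+1}$ is at most the right side of (2) for round $t$. Therefore
$$v^TJv=\sum_is_i^2\le2k^2\sum_{t\ge0}s_{2tk^2+1}^2\le2k^2\big(|v|_2^2+4^kv^TJ'v\big).\qquad\square$$

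The vectors $y_j=Y^Tx_j$ are independent, and
$$y_j\sim N(0,T_j),\qquad T_j=\sum_r\ell_{jr}\Sigma_r,\qquad\ell_{jr}\ge0,\qquad\sum_r\ell_{jr}=1.\tag{3}$$

We check that replacing $J$ by $J'$ increases $\varepsilon$ by at most a constant factor. The function $\rho_p(N)$ is nonincreasing, $\sqrt N\rho_p(N)$ is nondecreasing, and $\rho_p(1)\ge1/3$. In particular, $\rho_p(N)\le C\rho_p(1+N)$.

Let $(N_a',u_a')$ be an eigensystem of $J'$. Lemma 4 gives $N_b\langle u_b,u_a'\rangle^2\le C(1+N_a')$. Considering the cases $N_b\le1+N'_a$ and $N_b>1+N'_a$ separately, we obtain
$$|\langle u_b,u_a'\rangle|\,\rho_p(N_a')\le C\rho_p(N_b).$$
Expanding $g$ in the basis $(u_b)$ gives $\sum_a|\langle g,u'_a\rangle|\rho_p(N'_a)\le C\varepsilon$.

For the upper bound we may thus assume model (3), with $J=\sum_j\ell_j\ell_j^T$. Put
$$h_a=\langle g,u_a\rangle,\qquad S_a=\sum_ru_{ar}\Sigma_r .$$
Then $G=\sum_ah_aS_a$ and $\|S_a\|\le\sqrt k$. If $N_a>0$, the weights $b^a_j=\langle\ell_j,u_a\rangle/N_a$ satisfy
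$$\sum_jb^a_jT_j=S_a,\qquad|b^a|_2^2=\frac1{N_a},\qquad|b^a|_\infty\le\frac1{N_a}.\tag{4}$$
If $N_a=0$, put $b^a=0$.

## 3. Complex weights

Let $w_j=2e^{\mathrm i\theta_j}$, where the $\theta_j$ are independent of each other and of the data, with density $(1+\cos\theta)/(2\pi)$ on $[0,2\pi]$. Then
$$\mathbb Ew_j=1,\qquad\mathbb Ew_j^l=0\quad(l\ge2).\tag{5}$$
For a complex vector $b$, define
$$M(b)=\sum_jb_jT_j,\qquad Z(b)=\sum_jw_jb_j\,y_jy_j^T,\qquad F(b)=\mathbb E_w\operatorname{tr}e^{\mathrm iZ(b)}.$$
The statistic $F(b)$ is a function of the data alone.

**Proposition 5.** In model (3), suppose that $\sqrt p\,|b|_2$, $p\,|b|_\infty$ and $\|\operatorname{Im}M(b)\|$ are all at most $s$, where $0<s\le cp$. Then
$$\big\|F(b)-\operatorname{tr}e^{\mathrm iM(b)}\big\|_{L^2}\le Cse^{Cs}.$$

*Proof.* Write $Z=Z(b)$ and $M=M(b)$.

*An exponential moment.* Fix a real unit vector $x$. The real and imaginary parts of $x^T(Z-M)x$ are sums of independent centered variables with subexponential norms at most $C|b_j|$. Their moment generating functions at $\pm cp/s$ are therefore at most $\exp(Cp^2|b|_2^2/s^2)\le e^{Cp}$.

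The norm of a real symmetric matrix is at most twice the maximum absolute value of its quadratic form on a $1/4$-net of the sphere. Taking a net with at most $9^p$ points gives
$$\mathbb E\exp(cp\|Z-M\|/s)\le e^{Cp}.$$
When $s/p$ is small enough, Jensen's inequality gives $\mathbb Ee^{4\|Z-M\|}\le e^{Cs}$. Hence
$$\mathbb Ee^{4\|\operatorname{Im}Z\|}\le e^{Cs}.\tag{6}$$

*Variance.* We have $\nabla_{y_j}\operatorname{tr}e^{\mathrm iZ}=2\mathrm iw_jb_je^{\mathrm iZ}y_j$ and $T_j\preceq I$. The Gaussian Poincaré inequality, Cauchy–Schwarz and (6) give
$$\mathbb E|F-\mathbb EF|^2\le16\sum_j|b_j|^2\,\mathbb E\big[e^{2\|\operatorname{Im}Z\|}|y_j|_2^2\big]\le Cp|b|_2^2e^{Cs}\le Cs^2e^{Cs}.$$

*Bias.* Expand the exponential. By (5), $\mathbb E_w$ removes every term containing a repeated index. Thus $F$ is affine in each matrix $y_jy_j^T$ separately. By independence,
$$\mathbb EF=\mathbb E_w\operatorname{tr}e^{\mathrm i(M+\Delta)},\qquad\Delta=\sum_r\Big(\sum_j(w_j-1)b_j\ell_{jr}\Big)\Sigma_r .$$
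Here $\mathbb E\Delta=0$, and Hoeffding's inequality gives $\mathbb P(\|\Delta\|>t)\le Ce^{-cpt^2/s^2}$.

By Duhamel's formula, the second derivative of $t\mapsto e^{\mathrm i(M+t\Delta)}$ on $[0,1]$ has norm at most $\|\Delta\|^2e^{s+\|\Delta\|}$. The linear Taylor term has mean zero, so
$$|\mathbb EF-\operatorname{tr}e^{\mathrm iM}|\le p\,\mathbb E\|\Delta\|^2e^{s+\|\Delta\|}\le Cs^2e^{s+Cs^2/p}\le Cse^{Cs}.\qquad\square$$

**Remark.** The expectation $\mathbb E_w$ can be replaced by an average over $p$ independent draws of the weights. By Efron–Stein and (6), one draw has expected conditional variance at most $Cp^2|b|_2^2e^{Cs}\le Cps^2e^{Cs}$.

## 4. The upper bound in Theorem 1

Assume $g\ne0$, so that $\varepsilon>0$. Write $\Lambda=\log(ep)$ and $\rho_a=\rho_p(N_a)$. Let $\eta=\eta(k,q)>0$ be small, and set
$$\omega=\eta^2/\varepsilon .$$
We construct an estimator with risk $O(1/\omega)$. Until the last line of this section, constants do not depend on $\eta$.

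### 4.1 Estimating the characteristic function

Directions with $N_a<p$ are too noisy to use at full strength. We shrink them and then extrapolate.

Let $\mathcal A=\{a:N_a<p\}$. Introduce a complex variable $\zeta_a$ for each $a\in\mathcal A$, and fix $\zeta_a=1$ for the other indices. Put
$$G(\zeta)=\sum_a\zeta_ah_aS_a,\qquad b(\zeta)=\sum_a\zeta_ah_ab^a,\qquad D_a=\lfloor\eta/\rho_a\rfloor .$$
For an entire function $f(\zeta)$, truncate its Taylor series at the origin to degree at most $D_a$ in each $\zeta_a$, $a\in\mathcal A$. Let $\mathcal Tf$ be the value of this polynomial at $\zeta=(1,\dots,1)$. Define
$$\hat\varphi(t)=\mathcal T\big[F(t\,b(\zeta))\big],\qquad\varphi_0(t)=\mathcal T\big[\operatorname{tr}e^{\mathrm itG(\zeta)}\big].$$
Both equal $p$ at $t=0$.

Cauchy's formula represents $\mathcal T$ by a product of complex measures. If $D_a=0$, evaluate at $\zeta_a=0$; this includes the case $N_a=0$. If $D_a\ge1$, average against $\sum_{l=0}^{D_a}\zeta_a^{-l}$ on the circle $|\zeta_a|=N_a/p$. In the second case $\rho_a<1$, so the total variation of this factor is at most
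$$(1+p/N_a)^{D_a}\le e^{2\Lambda\rho_aD_a}\le e^{2\eta\Lambda}.$$

On the support of the product measure, $M(tb(\zeta))=tG(\zeta)$. For real $t$, (4) shows that the three quantities in Proposition 5 are at most
$$\sqrt k\,|t|\sum_a|h_a|\min\{1,\sqrt{p/N_a}\}\le2\sqrt k\,|t|\Lambda\varepsilon=2\sqrt k\,\eta^2\Lambda\,\frac{|t|}\omega .$$
For $|t|\le\omega$ and small $\eta$, this is at most $cp$. Proposition 5 and Minkowski's inequality give
$$\|\hat\varphi(t)-\varphi_0(t)\|_{L^2}\le C\frac{|t|}\omega\,\Lambda e^{C\eta\Lambda}\le C\frac{|t|}{\omega}\,p^{1/(2q)}\qquad(|t|\le\omega),\tag{7}$$
again for small $\eta$.

### 4.2 Smoothed eigenvalue counts

Fix an even integer $m>q+1$. Let $\kappa$ be the even probability density proportional to
$$\int_{x-1}^{x+1}\Big(\frac{\sin(y/m)}{y/m}\Big)^mdy .$$
Then $\kappa(x)\asymp(1+|x|)^{-m}$, and its Fourier transform $\hat\kappa$ is supported in $[-1,1]$. Its distribution function extends to the entire function
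$$\Phi(z)=\frac12+\frac1{2\pi}\int_{-1}^1\hat\kappa(t)\,\frac{e^{\mathrm itz}-1}{\mathrm it}\,dt,\qquad|\Phi(z)|\le C(1+|z|)e^{|\operatorname{Im}z|}.$$

The function $H(x)=\sum_j\Phi(\omega(\lambda_j-x))$ is a smoothed count of the eigenvalues above $x$. Estimate it by
$$\hat H(x)=\frac p2+\operatorname{Re}\frac1{2\pi}\int_{-\omega}^\omega\hat\kappa(t/\omega)\,\frac{e^{-\mathrm itx}\hat\varphi(t)-p}{\mathrm it}\,dt .$$
Replacing $\hat\varphi$ by $\varphi_0$ gives $H_0(x)=\mathcal T[\operatorname{tr}\Phi(\omega(G(\zeta)-xI))]$. By Plancherel and (7), the error $R=\hat H-H_0$ satisfies
$$\mathbb E\int_{\mathbb R}R(x)^2\,dx\le Cp^{1/q}/\omega.\tag{8}$$

Next we show that the truncation costs only a horizontal shift:
$$H(x+1/\omega)\le H_0(x)\le H(x-1/\omega)\qquad\text{for all }x.\tag{9}$$

**Lemma 6.** For real symmetric $A$ and complex symmetric $Z$,
$$|\operatorname{tr}\Phi(A+Z)-\operatorname{tr}\Phi(A)|\le Ce^{2\|Z\|}\operatorname{tr}\kappa(A).$$

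*Proof.* We have $\kappa(x+y)\le C(1+|y|)^m\kappa(x)$. For real $Z$, Weyl's inequality therefore gives the bound $C(1+\|Z\|)^{m+1}\operatorname{tr}\kappa(A)$.

In general write $Z=Z_1+\mathrm iZ_2$, with $Z_1,Z_2$ real, and consider
$$f(z)=\big[\operatorname{tr}\Phi(A+Z_1+zZ_2)-\operatorname{tr}\Phi(A)\big]\frac{e^{\mathrm i\|Z_2\|z}}{(z+\mathrm i)^{m+1}}.$$
The eigenvalues of $A+Z_1+zZ_2$ have imaginary parts at most $\|Z_2\||\operatorname{Im}z|$ in absolute value. So $f$ is holomorphic on the closed upper half-plane and tends to zero at infinity there. On the real axis, $|f|\le C(1+\|Z\|)^{m+1}\operatorname{tr}\kappa(A)$. The maximum principle gives the same bound at $z=\mathrm i$, which proves the lemma. $\square$

To prove (9), fix $x$ and put
$$f(\zeta)=\operatorname{tr}\Phi(\omega(G(\zeta)-xI))-H(x),\qquad\sigma(x)=\sum_j\kappa(\omega(\lambda_j-x)).$$
Then $f(1,\dots,1)=0$. Since $\omega|h_a|\le\eta^2/\rho_a\le\eta(D_a+1)$, Lemma 6 gives
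$$|f(\zeta)|\le C\sigma(x)\prod_{a\in\mathcal A}\exp\big(2\sqrt k\,\eta(D_a+1)|\zeta_a-1|\big).$$

In the variable $\zeta_a$, the truncation equals evaluation at $1$ minus the remainder functional
$$f\mapsto\frac1{2\pi\mathrm i}\oint_{|\zeta_a|=1/\eta}\frac{f(\zeta)\,d\zeta_a}{\zeta_a^{D_a+1}(\zeta_a-1)} .$$
Expand the product of these differences over $a\in\mathcal A$. The term with no remainder vanishes. In every other term, each remainder contributes a factor at most $2(\eta e^{4\sqrt k})^{D_a+1}\le C\eta$. Hence
$$|H_0(x)-H(x)|=|\mathcal Tf|\le C\eta\,\sigma(x).$$
Both $H(x-1/\omega)-H(x)$ and $H(x)-H(x+1/\omega)$ are at least $c\,\sigma(x)$. This proves (9) for small $\eta$.

### 4.3 From counts to eigenvalues

The spectrum of $G$ lies in $[-|g|_1,|g|_1]$. Our estimator is
$$\hat\lambda_j=-|g|_1+\operatorname{Leb}\big\{x\in[-|g|_1,|g|_1]:\ \hat H(x)>j-\tfrac12\big\}.$$

The function $H$ decreases strictly from $p$ to $0$. By (9),

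* $H_0(x)<j-\frac34$ when $x>H^{-1}(j-\frac34)+1/\omega$;
* $H_0(x)>j-\frac14$ when $x<H^{-1}(j-\frac14)-1/\omega$.

At such points, $\hat H$ and $H_0$ can lie on different sides of $j-\frac12$ only on the set
$$\Omega_j=\{x:\ \tfrac14\le|H_0(x)-j+\tfrac12|\le|R(x)|\}.$$
It follows that
$$|\hat\lambda_j-\lambda_j|\le\big(H^{-1}(j-\tfrac34)-\lambda_j\big)_++\big(\lambda_j-H^{-1}(j-\tfrac14)\big)_++\frac1\omega+\operatorname{Leb}\Omega_j.\tag{10}$$

The function $H/p$ is the survival function of a uniformly chosen eigenvalue plus an independent variable $\xi/\omega$, where $\xi$ has density $\kappa$. Optimality of the monotone coupling gives
$$\sum_j\int_{j-1}^j|H^{-1}(y)-\lambda_j|^q\,dy\le p\,\mathbb E|\xi|^q/\omega^q .$$
By monotonicity, the $q$th power of either of the first two terms in (10) is at most four times the $j$th integral. These terms therefore contribute at most $C/\omega$ to the loss.

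A point $x$ belongs to at most $(2|R(x)|+1)\mathbf 1\{|R(x)|\ge\frac14\}\le24R(x)^2$ of the sets $\Omega_j$. By (8),
$$\mathbb E\Big(\frac1p\sum_j(\operatorname{Leb}\Omega_j)^q\Big)^{1/q}\le p^{-1/q}\,\mathbb E\sum_j\operatorname{Leb}\Omega_j\le C/\omega .$$
Thus $\mathfrak R_q\le C/\omega=C\eta^{-2}\varepsilon$, proving the upper bound. $\square$

## 5. The lower bound in Theorem 1

Return to the full reduced model (1). Since $\mathfrak R_q\ge\mathfrak R_1$, it suffices to show that every unit vector $u\in\mathbb R^k$ satisfies
$$\mathfrak R_1\ge c\,|\langle g,u\rangle|\,\rho_p(N),\qquad N=u^TJu.\tag{11}$$

Take $\Sigma_r=\frac12(I+u_rA)$, with $A$ symmetric and $\|A\|\le1$. Then $G$ is a known multiple of the identity plus $\frac12\langle g,u\rangle A$. After multiplication by $\sqrt2$, the data have law
$$N(0,\ I+\Theta\otimes A),\qquad\|\Theta\|\le1,\qquad\operatorname{tr}\Theta^2\le N,\tag{12}$$
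where $\Theta=K(u)$. We show that estimating the spectrum of $A$ in (12) has risk at least $c\rho_p(N)$.

### 5.1 Changing one eigenvalue at a time

Fix $1\le p_0<p$ and $0<\tau<1$. For a probability measure $\mu$ on $[-\tau,\tau]$, define the prior
$$A=O\operatorname{diag}(d_1,\dots,d_p)O^T .$$
Here $d_1=\dots=d_{p_0}=0$, the other $d_j$ are i.i.d. with law $\mu$, and $O$ is an independent Haar orthogonal matrix. Let $P_\mu$ be the resulting law of the data in (12).

**Lemma 7.** If $\mu$ and $\nu$ have the same moments through order $L$, then
$$\operatorname{TV}(P_\mu,P_\nu)^2\le p^2\sum_{l>L}\tau^{2l}\prod_{i=0}^{l-1}\frac{N+2i}{p_0+2i}.\tag{13}$$

*Proof.* The data have the law of $\Xi O^T$, where, given the $d_j$, the columns of $\Xi$ are independent vectors $\xi_j\sim N(0,I+d_j\Theta)$. Two matrices with the same Gram matrix $\Xi\Xi^T$ differ by an orthogonal factor on the right. So the conditional law of $\Xi O^T$ given $\Xi$ depends only on
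$$\Xi\Xi^T=W+\sum_{j>p_0}\xi_j\xi_j^T,\qquad W=\sum_{j\le p_0}\xi_j\xi_j^T .$$
It suffices to compare the laws of this sum.

The summands are independent. Change their mixing law from $\mu$ to $\nu$ one at a time. Adding a common independent matrix cannot increase total variation, so
$$\operatorname{TV}(P_\mu,P_\nu)\le p\operatorname{TV}\big(W+\xi_\mu\xi_\mu^T,\ W+\xi_\nu\xi_\nu^T\big),\tag{14}$$
where $\xi_\mu$ denotes one column with $d\sim\mu$.

For any unit vector $v\in\mathbb R^{p_0+1}$, the matrix $W+\xi_\mu\xi_\mu^T$ is distributed as the Gram matrix of a Gaussian matrix with covariance $I+d\,\Theta\otimes vv^T$, where $d\sim\mu$. Take $v$ uniform on the sphere. Let $\mathcal L_{d,v}$ be the density of this Gaussian matrix relative to the standard Gaussian law, and let $\mathcal L_\mu$ be its average over $d$ and $v$.

If $\theta_i$ are the eigenvalues of $\Theta$, Gaussian integration gives
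$$\mathbb E_0\,\mathcal L_{d,v}\mathcal L_{d',v'}=\prod_i\big(1-dd'\theta_i^2\langle v,v'\rangle^2\big)^{-1/2}.$$
Write $(x)_l=x(x+1)\cdots(x+l-1)$. Since $\sum_i\theta_i^{2j}\le N$ for all $j\ge1$,
$$\prod_i(1-x\theta_i^2)^{-1/2}=\exp\Big(\sum_{j\ge1}\frac{x^j}{2j}\sum_i\theta_i^{2j}\Big)=\sum_la_lx^l,\qquad0\le a_l\le\frac{(N/2)_l}{l!}.$$
For independent uniform $v,v'$,
$$\mathbb E\langle v,v'\rangle^{2l}=\frac{(1/2)_l}{((p_0+1)/2)_l}\le\frac{l!}{(p_0/2)_l}.$$
Consequently,
$$\mathbb E_0(\mathcal L_\mu-\mathcal L_\nu)^2=\sum_la_l\,\mathbb E\langle v,v'\rangle^{2l}\Big(\int x^l\,d(\mu-\nu)\Big)^2\le4\sum_{l>L}\tau^{2l}\frac{(N/2)_l}{(p_0/2)_l}.$$
The distance on the right of (14) is at most $\frac12\|\mathcal L_\mu-\mathcal L_\nu\|_{L^2}$. This proves (13). $\square$

### 5.2 Separated spectra with matching moments

The next lemma is a weighted form of the usual Chebyshev construction; compare [10, Proposition 2].

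**Lemma 8.** For $\eta\in(0,1/2)$ and every $L\ge L_0(\eta)$, there are probability measures $\mu,\nu$ on $[-1,1]$, with the same moments through order $L$, such that
$$\nu\{x:\operatorname{dist}(x,\operatorname{supp}\mu)\ge(1-\eta)\pi/L\}\ge1-\eta .$$

*Proof.* Fix a positive integer $r$, and put $M=L+2r+1$. Give the angles $\phi=\pi i/M$, for $0\le i<2M$, weights proportional to $\sin^{2r}\phi$. Let $\mu$ and $\nu$ be the laws of $\cos\phi$ conditional on $i$ being even and odd, respectively.

Each of the two grids integrates trigonometric polynomials of degree less than $M$ exactly. So the moments agree through order $L$, and $\int x^2\,d\nu=1/(2r+2)$ when $L\ge2$.

At an odd grid point, the distance from $\cos\phi$ to $\operatorname{supp}\mu$ is $\pi|\sin\phi|/M+O(M^{-2})$. Choose $r$ large and apply Markov's inequality to $\cos^2\phi$. Then choose $L_0$ large. $\square$

We use the following testing bound. Suppose a real parameter equals $z_0$ under one prior, and is at least $z_0+\Delta$ with probability at least $1-\alpha$ under another. Then its minimax absolute risk is at least
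$$\tfrac12\Delta\,(1-\alpha-\operatorname{TV}),\tag{15}$$
where TV is the distance between the two data laws. Indeed, with $Z=\min\{\Delta,|\hat z-z_0|\}$, the two Bayes risks are at least $\mathbb E_0Z$ and $\mathbb E_1(\Delta-Z)-\alpha\Delta$.

Scale the measures of Lemma 8 by $\tau$. Apply (15) to $p^{-1}\sum_j\operatorname{dist}(d_j,\operatorname{supp}\mu)$, which is 1-Lipschitz for our loss with $q=1$. It is constant under the $\mu$-prior. Under the $\nu$-prior, at least $(1-2\eta)(p-p_0)$ of the random terms are at least $(1-\eta)\pi\tau/L$, with probability tending to one as $p-p_0\to\infty$.

Thus, if $p-p_0\to\infty$ and the right side of (13) tends to zero, the risk for the spectrum of $A$ is at least
$$(1-o(1))(1-\eta)(1-2\eta)\,\frac{p-p_0}{p}\cdot\frac{\pi\tau}{2L}.\tag{16}$$

### 5.3 Choice of parameters

First suppose $p$ exceeds a large absolute constant. Take $\eta=1/4$, $L_0=L_0(1/4)$ and $p_0=\lceil p/2\rceil$.

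*Case $N\ge p/36$.* Take $\tau^2=\frac14\min\{1,p_0/N\}$ and $L=L_0+\lceil2\log_2p\rceil$. Each factor in the product in (13) is at most $\max\{1,N/p_0\}$. Hence $\operatorname{TV}^2\le p^24^{-L}\le p^{-2}$. The bound (16) is at least $c\sqrt{p/N}/\log p\ge c\rho_p(N)$.

*Case $N<p/36$.* Put $\gamma=p/\max\{N,\sqrt p\}$, so that $36\le\gamma\le\sqrt p$. Take $\tau=1/2$ and $L=L_0+\lceil8\log p/\log\gamma\rceil$, which is at most $\sqrt p$. Every factor in the product in (13) is at most one. The first $L$ factors are at most $6/\gamma\le\gamma^{-1/2}$. Hence $\operatorname{TV}^2\le p^2\gamma^{-L/2}\le p^{-2}$. The bound (16) is at least $c\log\gamma/\log p\ge c\rho_p(N)$.

Finally, suppose $p$ is bounded. Compare $A=0$ with $A=\tau I$, where $\tau=\frac12\min\{1,(pN)^{-1/2}\}$. Then
$$1+\chi^2=\prod_i(1-\tau^2\theta_i^2)^{-p/2}\le e^{1/4},$$
so $\operatorname{TV}\le1/2$. By (15), the risk is at least $\tau/4\ge c\rho_p(N)$.

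This proves (11) and completes the proof of Theorem 1. $\square$

## 6. Proof of Theorem 2

Put $\gamma=p/n$ and fix a small $\eta>0$. By hypothesis, $\log p/\log\gamma$ tends to infinity and is $o(\log p)$, and $n=p^{1-o(1)}$.

**Lower bound.** Use Section 5 with $\Sigma=(I+A)/2$, $N=n$, and
$$p_0=\lceil\eta p\rceil,\qquad\tau=1-\eta,\qquad L=\lceil(2+\eta)\log p/\log\gamma\rceil .$$
Eventually $L\le n\le p_0$, so (13) gives
$$\operatorname{TV}^2\le\eta^{-1}p^2\big(3/(\eta\gamma)\big)^L\le p^{-\eta+o(1)} .$$
By (16), $\mathfrak R_1\ge(1-O(\eta)-o(1))\,\pi/(4L)$. Letting $\eta\to0$ gives the required lower bound.

**Upper bound.** For $1\le l\le n$, the cycle statistic [13, 10]
$$\hat m_l=\frac{(n-l)!}{n!}\sum_{j_1,\dots,j_l\text{ distinct}}\langle y_{j_1},y_{j_2}\rangle\cdots\langle y_{j_l},y_{j_1}\rangle$$
is unbiased for $\operatorname{tr}\Sigma^l$. We claim that
$$\operatorname{Var}\hat m_l\le(C\gamma)^l.\tag{17}$$

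This is immediate for $l=1$. For $l\ge2$, put $\Gamma=YY^T-(\operatorname{tr}\Sigma)I_n$ and $W=\operatorname{diag}(w_j)$. The sum over distinct indices uses no diagonal entries of $YY^T$. By (5), it equals $\mathbb E_w\operatorname{tr}(W\Gamma)^l$. Its gradient in $Y$ therefore has Frobenius norm at most $2l\,2^l\|\Gamma\|^{l-1}\|Y\|_F$.

For a unit vector $x\in\mathbb R^n$, we have $Y^Tx\sim N(0,\Sigma)$. So $\mathbb Ee^{tx^T\Gamma x}\le e^{Cpt^2}$ for $|t|\le1/4$. Taking $t=\pm\frac14\sqrt{n/p}$ and using a net gives
$$\mathbb E\exp\big(c\sqrt{n/p}\,\|\Gamma\|\big)\le e^{Cn}.$$
Hence $(\mathbb E\|\Gamma\|^{r})^{1/r}\le C\sqrt{np}$ for $1\le r\le4n$. Also $\mathbb E\|Y\|_F^4\le3(np)^2$ and $n!/(n-l)!\ge(n/e)^l$. The Gaussian Poincaré inequality and Cauchy–Schwarz now give (17).

Let $D=\lfloor(2-\eta)\log p/\log\gamma\rfloor$. We use Favard's classical theorem [5, Chapter 7] in the following form. Let $\psi$ be the $2\pi$-periodic function equal to $(\pi-\theta)/(2\pi)$ on $(0,2\pi)$. There is an odd trigonometric polynomial $\psi_D$, of degree at most $D$, with
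$$\int_0^{2\pi}|\psi-\psi_D|=\frac{\pi}{2(D+1)} .$$

Write $\lambda=\cos^2(\theta/2)$ and $x=\cos^2(\phi/2)$, with $\theta,\phi\in[0,\pi]$. For each $\lambda$ and almost every $x$,
$$\mathbf 1\{\lambda>x\}=\phi/\pi+\psi(\phi-\theta)+\psi(\phi+\theta).$$
Replacing $\psi$ by $\psi_D$ gives a polynomial $P_x(\lambda)$ of degree at most $D$. It is bounded by $CD$ on $[0,1]$, so its coefficients are at most $C^D$. Since $|dx|\le\frac12d\phi$ and $\psi-\psi_D$ is odd,
$$\int_0^1\big|P_x(\lambda)-\mathbf 1\{\lambda>x\}\big|\,dx\le\frac{\pi}{4(D+1)}.$$

Obtain $\hat H(x)$ from $\operatorname{tr}P_x(\Sigma)$ by replacing each $\operatorname{tr}\Sigma^l$, $l\ge1$, with $\hat m_l$. Set $\hat\lambda_j=\operatorname{Leb}\{x\in[0,1]:\hat H(x)>j-\frac12\}$. Summing over the levels $j$ gives
$$\sum_j|\hat\lambda_j-\lambda_j|\le\int_0^1\big|\hat H(x)-\#\{j:\lambda_j>x\}\big|\,dx+\tfrac12 .$$
By (17),
$$\mathfrak R_1\le\frac\pi{4(D+1)}+\frac{C^D\gamma^{D/2}}p\le\frac{\pi\log\gamma}{4(2-\eta)\log p}+p^{-\eta/2+o(1)}.$$
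Let $p\to\infty$ and then $\eta\to0$. $\square$

## 7. Proof of Theorem 3

We use Chebyshev polynomials as in support-size estimation [14]. For $0<a<b$, let $P_{D,[a,b]}$ be the degree-$D$ Chebyshev polynomial transferred to $[a,b]$. It is bounded by one there, and
$$|P_{D,[a,b]}(0)|=\tfrac12(z^D+z^{-D}),\qquad z=\frac{\sqrt b+\sqrt a}{\sqrt b-\sqrt a}.\tag{18}$$

**Upper bound.** Lemma 4 gives $J'\succeq cpI$ for large $p$. By (4), there is a real weight vector $b$ with $M(b)=\Sigma_1$, $|b|_2\le C/\sqrt p$ and $|b|_\infty\le C/p$.

Proposition 5 applies to $tb$ for complex $|t|\le cp$, with $s=C|t|$. Put $\hat m_l=\mathrm i^{-l}\partial_t^lF(tb)|_{t=0}$. Cauchy's formula on the circle $|t|=l$ gives
$$\|\hat m_l-\operatorname{tr}\Sigma_1^l\|_{L^2}\le C^l\qquad(1\le l\le cp).\tag{19}$$

Let $P=P_{D,[\delta,1]}/P_{D,[\delta,1]}(0)$. Then $P(0)=1$, and $|P|\le2e^{-2D\sqrt\delta}$ on $[\delta,1]$ by (18). For $\delta\le1/2$, its coefficients are at most $C^D$. Estimate $p^{-1}\operatorname{tr}P(\Sigma_1)$ by substituting the $\hat m_l$. By (19), the resulting risk for the null-space fraction is at most
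$$2e^{-2D\sqrt\delta}+C^D/p .$$
Take $D=\lfloor c\log p\rfloor$, with $c$ small enough that the second term is at most $p^{-1/2}$.

**Lower bound.** Set $\Sigma_1=A/B$, and $\Sigma_r=I$ for $r\ge2$. Multiplying the data on the left by $(I-K_1)^{-1/2}$ gives model (12), with
$$\Theta=B^{-1}K_1(I-K_1)^{-1},\qquad N=Bp .$$
Take $p_0=\lceil p/2\rceil$, $\tau^2=1/(8B)$ and $L=\lceil2\log_2p\rceil$. By (13), any two laws on $[0,\tau]$ with $L$ matching moments give $\operatorname{TV}\le1/p$.

Assume $B\delta\le\tau/2$. Let $x_0,\dots,x_L$ be the extremal points of $P_{L,[B\delta,\tau]}$, in increasing order. Lagrange interpolation gives weights $a_i$ such that $P(0)=\sum_ia_iP(x_i)$ for every polynomial of degree at most $L$. The signs of the $a_i$ alternate, so by (18),
$$S:=\sum_i|a_i|=|P_{L,[B\delta,\tau]}(0)|\le p^{C\sqrt\delta}.$$

Consider the signed measure with mass $1$ at zero and mass $-a_i$ at $x_i$. It annihilates polynomials of degree at most $L$, and its positive and negative parts each have mass $(1+S)/2\le S$. Normalize these parts to probability measures $\mu$ and $\nu$. They have $L$ matching moments and are supported on $\{0\}\cup[B\delta,\tau]$. Moreover, $\mu\{0\}\ge1/S$ and $\nu\{0\}=0$.

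Both priors respect the spectral gap. Under the $\nu$-prior, $\dim\ker\Sigma_1=p_0$. Under the $\mu$-prior, it equals $p_0$ plus a binomial variable with $p-p_0$ trials and success probability at least $1/S$.

For $\delta\le c$ we have $S\le\sqrt p$, so this binomial variable exceeds $p/(4S)$ with probability tending to one. By (15), the minimax risk is at least $c/S\ge c\,p^{-C\sqrt\delta}$. $\square$
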